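\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Arg}{Arg}

\begin{document}

\title{Almost representations of surface groups in the operator norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a_1,b_1,\dots,a_g,b_g$ be unitary matrices whose product of commutators is within $\delta<2$ of the identity in the operator norm. Kazhdan found a winding number which can prevent such a tuple from being close to a representation of the surface group. We prove that there is no other obstruction. If the winding number vanishes, then there is a representation of the same dimension within distance $C\sqrt{\delta/g}$, where $C$ is an absolute constant. This order is optimal in both $\delta$ and $g$. The case $g=1$ gives the sharp exponent $1/2$ for almost commuting unitaries. We also prove that the fundamental groups of closed non-orientable surfaces of genus at least five are matricially stable.
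\end{abstract}

\maketitle

\section{Introduction}

Let $U(n)$ be the unitary group of $M_n(\bC)$, with the operator norm $\|\cdot\|$. We write $\kappa(a,b)=aba^{-1}b^{-1}$, and keep the symbol $[A,B]$ for $AB-BA$. The fundamental group of the closed orientable surface of genus $g\geq1$ is
$$
\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid \kappa(a_1,b_1)\cdots\kappa(a_g,b_g)\rangle .
$$
For two tuples $x=(x_j)$ and $x'=(x_j')$ of matrices, put $d(x,x')=\max_j\|x_j-x_j'\|$.

\begin{defn}
For $x=(a_1,b_1,\dots,a_g,b_g)\in U(n)^{2g}$, let
$$
\Phi_g(x)=\kappa(a_1,b_1)\cdots\kappa(a_g,b_g),\qquad \delta(x)=\|\Phi_g(x)-1\|.
$$
We call $x$ a \emph{representation} if $\delta(x)=0$. If $\delta(x)<2$, the \emph{winding number} of $x$ is
$$
\omega(x)=\frac1{2\pi i}\tr\log\Phi_g(x),
$$
where $\log$ is the principal logarithm. It is an integer because $\det\Phi_g(x)=1$.
\end{defn}

The stability problem asks whether a tuple with small $\delta(x)$ is close to a representation, uniformly in $n$. Voiculescu \cite{V} showed that this fails for $g=1$, and Kazhdan \cite{K} showed that it fails in higher genus. The reason is that $\omega(x)$ can be nonzero while $\delta(x)$ is arbitrarily small (see also \cite{EL}). Obstructions of this kind are now known for many groups (see \cite{D,ESS}). The remaining problem is whether $\omega$ is the only obstruction.

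For self-adjoint matrices, Lin \cite{Lin} proved that almost commuting pairs are close to commuting pairs. Kachkovskiy and Safarov \cite{KS} obtained the optimal exponent $1/2$ in that theorem. For surface groups, the closest earlier results that we know are the following two.

\medskip
\noindent{\bf Theorem A} (Gong--Lin \cite{GL}, Eilers--Loring--Pedersen \cite{ELP}). For every $\eps>0$ there is $\delta>0$ such that, for all $n$, every $x\in U(n)^2$ with $\delta(x)<\delta$ and $\omega(x)=0$ is within $\eps$ of a commuting pair of unitaries.

\medskip
\noindent{\bf Theorem B} (Willett \cite{W}). For every $g$ and $\eps>0$ there is $\delta>0$ with the following property. If $x\in U(n)^{2g}$, $\delta(x)<\delta$ and $\omega(x)=0$, then there is a finite dimensional representation $y$ such that $x\oplus y$ is within $\eps$ of a representation.

\medskip
Dor-On, Hall and Kachkovskiy \cite{DHK} made Theorem A quantitative, with the bound $C\delta^{1/30}$. As far as we know, it has been open whether the exponent can be raised to $1/2$. For $g\geq2$ it has been open whether the summand $y$ in Theorem B can be removed, with any rate.

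We answer both questions. We prove that there is an absolute constant $C$ such that, for all $g,n\geq1$, every $x\in U(n)^{2g}$ with $\delta(x)<2$ and $\omega(x)=0$ satisfies
\begin{equation}\label{E:main}
d(x,x')\leq C\sqrt{\delta(x)/g}\qquad\text{for some representation }x'\in U(n)^{2g}.
\end{equation}
For $g\geq2$ this follows from our main theorem, Theorem \ref{T:open}. It says that $\Phi_2:U(n)^4\to SU(n)$ is open at every point, with a square root modulus independent of $n$. Its proof does not use Lin's theorem.

One of our tools is an elementary device used by Li, Li and Vel\'azquez Ruiz \cite{LLR}, following \cite{Lin2,PW}, to compute the exponential length of commutator unitaries. They lift the eigenvalues of a continuous family of unitaries to real branches, and use the fact that determinant one keeps the sum of the branches constant. We apply this device three times. Applied to a matrix which encodes the second derivative of $\Phi_2$, it produces more positive directions than the first derivative can remove (Lemma \ref{L:count}). It keeps the error traceless during our iteration (Lemma \ref{L:half}). Finally, it gives the equality of dimensions needed to cut a torus open (Lemma \ref{L:cut}).

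Several other ideas are borrowed. The second derivative of $\Phi_g$ is the cup product form of Goldman \cite{G}, and Lemma \ref{L:count} is in the spirit of Meyer's signature computations \cite{M}. Absorbing an error into the square of an oscillation goes back to Nash \cite{N}, and index conditions for openness are standard in control theory \cite{AS}. Random walks with a covariance chosen by convex programming come from discrepancy theory \cite{B}. Random perturbations tangent to the constraints were used for the Paulsen problem in \cite{KLLR}. The main new step is Proposition \ref{P:step}, which makes second order control uniform in $n$.

Section 2 contains the preliminaries, and Section 3 the proof of the main theorem. Section 4 treats $g=1$. In Section 5 we show that \eqref{E:main} is optimal, and we treat non-orientable surfaces.

\section{Notation and some known results}

All Hilbert spaces are finite dimensional. The trace $\tr$, the trace norm $\|\cdot\|_1$ and the Hilbert--Schmidt norm $\|\cdot\|_2$ are not normalized. We write $T_+$ for the positive part of a self-adjoint operator $T$, and $1_I(T)$ for its spectral projections. For a unitary $u$, let $\Arg u$ be the self-adjoint operator with spectrum in $(-\pi,\pi]$ such that $u=e^{i\Arg u}$. Then $\|\Arg u\|\leq\frac\pi2\|u-1\|$.

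\begin{defn}
Let $\Omega$ be the set of matrices, of a given size, with no eigenvalue in $(-\infty,0]$. For $A\in\Omega$, let $\theta_1(A)\leq\theta_2(A)\leq\cdots$ be the arguments in $(-\pi,\pi)$ of the eigenvalues of $A$, with algebraic multiplicity. Put $\Lambda(A)=\sum_j\theta_j(A)$.
\end{defn}

The branches $\theta_j$ are continuous on $\Omega$, and $e^{i\Lambda(A)}=\det A/|\det A|$. This gives the form of the device from \cite{LLR} that we need.

\begin{prop}\label{P:branch}
The function $\Lambda$ is continuous. It is constant on each connected subset of $\Omega$ on which $\det A/|\det A|$ is constant. Along a smooth path in $\Omega$,
$$
\frac{d}{dt}\Lambda(A_t)=\operatorname{Im}\tr(A_t^{-1}A_t').
$$
\end{prop}

Every invertible matrix with positive semidefinite real part belongs to $\Omega$.

\begin{lem}\label{L:inertia}
Let $A=H+iK$ be invertible, where $H\geq0$ and $K=K^*$. If $\dim\ker H\geq k$ and $K$ has exactly $m$ positive eigenvalues, then $\Lambda(A)\leq\frac\pi2(2m-k)$.
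\end{lem}

\begin{proof}
For $\eps>0$ put $H_\eps=H+\eps^2$ and $A_\eps=H_\eps+i(K-\eps)$. Apply Proposition \ref{P:branch} to the path $H_\eps^{-t/2}A_\eps H_\eps^{-t/2}$, $0\leq t\leq 1$. We get $\Lambda(A_\eps)=\sum_j\arctan\lambda_j$, where the $\lambda_j$ are the eigenvalues of $H_\eps^{-1/2}(K-\eps)H_\eps^{-1/2}$. At most $m$ of them are positive.

The intersection of $\ker H$ with the nonpositive spectral subspace of $K$ has dimension at least $k-m$. On this intersection, $\langle(K-\eps)\xi,\xi\rangle\leq-\eps^{-1}\langle H_\eps\xi,\xi\rangle$. By the min-max principle, at least $k-m$ of the $\lambda_j$ are at most $-1/\eps$. Now let $\eps\to0$.
\end{proof}

The next estimates are standard.

\begin{prop}\label{P:lip}
\begin{enumerate}
\item For $\varphi\in C^\infty(\bT)$ and unitaries $u,u'$, we have $\|\varphi(u)-\varphi(u')\|\leq C_\varphi\|u-u'\|$. The same holds for $\varphi\in C_c^\infty(\bR)$ and self-adjoint operators. In both settings, if $I,J$ are disjoint closed sets and one of them is compact, then $\|1_I(u)1_J(u')\|\leq C_{I,J}\|u-u'\|$.
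\item If $D=D^*$, then $\|[T,e^{iD}]\|_1\leq\|[T,D]\|_1$ and $\|[T,D(1+D^2)^{-1/2}]\|_1\leq\|[T,D]\|_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows by Fourier expansion. For its last assertion take $\varphi=1$ on $I$ and $\varphi=0$ on $J$. The first inequality in (2) follows from Duhamel's formula. The derivative of $t(1+t^2)^{-1/2}$ is $(1+t^2)^{-3/2}$. This is an average of the functions $e^{-rt^2}$, $r>0$, so it is the Fourier transform of a probability measure $\nu$. Hence $t(1+t^2)^{-1/2}=\int(e^{it\lambda}-1)(i\lambda)^{-1}d\nu(\lambda)$, and the second inequality follows from the first.
\end{proof}

The following is a version of Connes' integration trick \cite{C}. We include a proof because $T$ is not assumed to be positive.

\begin{lem}\label{L:connes}
Let $T=T^*$, $e_t=1_{(t,\infty)}(T)$ and $\|y\|\leq1$. Then, with an absolute constant $C$,
$$
\int_0^\infty\|[e_t,y]\|_2^2\,dt\leq C\,\|T\|_1^{1/2}\,\|[T,y]\|_1^{1/2}.
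$$
\end{lem}

\begin{proof}
Taking real and imaginary parts, we may assume that $y=y^*$. In an eigenbasis of $T$, with eigenvalues $t_i$, the integral equals $\sum_{i,j}|(t_i)_+-(t_j)_+|\,|y_{ij}|^2$. The pairs in which exactly one of $t_i,t_j$ is positive contribute at most
$$
2\tr\big(e_0[T,y](1-e_0)y\big)\leq2\|[T,y]\|_1\leq 2\big(2\|T\|_1\|[T,y]\|_1\big)^{1/2}.
$$
Let $A$ and $z$ be the compressions of $T$ and $y$ to the range of $e_0$. By the Cauchy--Schwarz inequality, the other pairs contribute at most $2\|A\|_1^{1/2}\|[A^{1/2},z]\|_2$. Moreover,
$$
\|[A^{1/2},z]\|_2\leq2\|[A^{1/2},e^{iz}]\|_2\leq2\|[A,e^{iz}]\|_1^{1/2}\leq2\|[T,y]\|_1^{1/2}.
$$
The first inequality holds entrywise in an eigenbasis of $z$. The second is the Powers--St{\o}rmer inequality $\|A^{1/2}-B^{1/2}\|_2^2\leq\|A-B\|_1$ for $A,B\geq0$ \cite{PS}. The third follows from Proposition \ref{P:lip}(2).
\end{proof}

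The last result is used only in Section 4.

\begin{thm}[\cite{KS}]\label{T:KS}
There is an absolute constant $C$ such that every square matrix $A$ is within $C\|[A,A^*]\|^{1/2}$ of a normal matrix.
\end{thm}

\section{Main theorem}

We begin with linear algebra. Let $U_1,\dots,U_4$ be unitaries on a Hilbert space $E$. Define $J_1,\dots,J_8:E^4\to E$ by
$$
(J_1\xi,\dots,J_8\xi)=(\xi_1,\ \xi_2,\ -U_1\xi_1,\ -U_2\xi_2,\ \xi_3,\ \xi_4,\ -U_3\xi_3,\ -U_4\xi_4).
$$
For a self-adjoint operator $T$ on $E$, put
$$
L=\sum_{k=1}^8J_k=(1-U_1,\dots,1-U_4),\qquad
K_T=\frac1{2i}\sum_{k<l}(J_k^*TJ_l-J_l^*TJ_k).
$$
We write $K$ for $K_T$ when $T=1$. These operators on $E^4$ are self-adjoint, and $\|K\|\leq28$. Put $c_0=10^{-4}$.

\begin{lem}\label{L:count}
The operator $K$ has at least $\frac54\dim E$ eigenvalues greater than $c_0$. Consequently, for every contraction $X:E^4\to E$, the operator $M=(1-X^*X)K(1-X^*X)$ satisfies
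$$
\tr(M_+^3)\geq\tfrac14c_0^3\dim E.
$$
\end{lem}

\begin{proof}
Let $N=\dim E$ and $B=1+\sum_{k<l}J_k^*J_l$. Since $\sum_kJ_k^*J_k=2$, we have
$$
B=\tfrac12L^*L+iK .
$$
On $E^2\oplus E^2$ the operator $B$ is block upper triangular, and its off-diagonal block has norm at most $8$. Its first diagonal block is
$$
\begin{bmatrix}1-U_1&1-U_2+U_1^*U_2\\-U_1&1-U_2\end{bmatrix}
=\begin{bmatrix}1&1-U_1^*\\0&1\end{bmatrix}
\begin{bmatrix}0&U_1^*\\-U_1&0\end{bmatrix}
\begin{bmatrix}1&-U_1^*(1-U_2)\\0&1\end{bmatrix}.
$$
The second is the same with $U_3,U_4$ in place of $U_1,U_2$. Thus $\det B=1$ and $\|B^{-1}\|\leq9+9\cdot8\cdot9<700$.

When all $U_j=1$, the eigenvalues of $B$ are $i$ and $-i$, with equal multiplicities. Since $U(N)^4$ is connected, Proposition \ref{P:branch} gives $\Lambda(B)=0$ for every choice of the $U_j$. For $0\leq t\leq c_0$ we have $\|(B-it)^{-1}\|\leq1400$, so
$$
|\Lambda(B-ic_0)|\leq4N\cdot1400\,c_0\leq\tfrac\pi4N.
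$$
Let $m$ be the number of eigenvalues of $K$ greater than $c_0$. Since $\dim\ker L\geq3N$, Lemma \ref{L:inertia} gives $-\frac\pi4N\leq\frac\pi2(2m-3N)$. Hence $m\geq\frac54N$.

The corresponding spectral subspace meets $\ker X$ in a space of dimension at least $N/4$. On that space $\langle M\xi,\xi\rangle=\langle K\xi,\xi\rangle\geq c_0\|\xi\|^2$. So $M$ has at least $N/4$ eigenvalues which are at least $c_0$.
\end{proof}

Next we insert a weight $T$ which almost commutes with the data.

\begin{lem}\label{L:weight}
There are absolute constants $\eta,c_1>0$ with the following property. Let $X=(X_1,\dots,X_4):E^4\to E$ be a contraction, and put $R=1-X^*X$. Let $T$ be self-adjoint on $E$ with $\tr T=0$, and suppose that
$$
\|[T,U_j]\|_1\leq\eta\|T\|_1,\qquad\|[T,X_j]\|_1\leq\eta\|T\|_1\qquad(1\leq j\leq4).
$$
Then $\tr(RK_TR)_+\geq c_1\|T\|_1$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of such data, with $\|T\|_1=1$, along which the eight commutators tend to zero in trace norm and $\tr(RK_TR)_+\to0$. We suppress the index of the sequence.

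Let $\tilde T=T^{\oplus4}$ and $M=RKR$. Then $\|RK_TR-M\tilde T\|_1=o(1)$. By polynomial approximation on $[-28,28]$, also $\|[\tilde T,M_+^2]\|_1=o(1)$. Let $P=1_{(0,\infty)}(\tilde T)$. Since $0\leq M_+PM_+\leq28^2$,
\begin{equation}\label{E:test}
\begin{split}
28^2\tr(RK_TR)_+&\geq\tr(M_+PM_+RK_TR)\\
&=\tr(M_+PM_+^2\tilde T)+o(1)=\tr(\tilde T_+M_+^3)+o(1).
\end{split}
\end{equation}

Put $e_t=1_{(t,\infty)}(T)$. Then $T_+=\int_0^\infty e_t\,dt$ and $\int_0^\infty\tr e_t\,dt=\frac12$. On $e_tE$, let $U_j(t)$ be a unitary factor in the polar decomposition of $e_tU_je_t$, and let $X_j(t)=e_tX_je_t$. Let $M(t)$ be the operator of Lemma \ref{L:count} built from these data.

Let $y$ be one of $U_j,U_j^*,X_j,X_j^*$, and let $y(t)$ be the corresponding operator on $e_tE$, extended by zero. Then
$$
\|ye_t-y(t)\|_2\leq2\|[e_t,y]\|_2 .
$$
For unitary $y$ this uses $(1-\sigma)^2\leq1-\sigma^2$ for the singular values $\sigma$ of the compression. A telescoping sum now gives, for each word in these operators,
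$$
|\tr(e_ty_1\cdots y_r)-\tr(y_1(t)\cdots y_r(t))|\leq2\|e_t\|_2\sum_{k=1}^r\|[e_t,y_k]\|_2 .
$$
The integral of the right side over $t>0$ is $o(1)$, by the Cauchy--Schwarz inequality and Lemma \ref{L:connes}. Therefore
$$
\tr(\tilde T_+\varphi(M))=\int_0^\infty\tr\varphi(M(t))\,dt+o(1)
$$
for every polynomial $\varphi$. By uniform approximation, the same holds for $\varphi(\lambda)=\lambda_+^3$. Lemma \ref{L:count} then gives $\tr(\tilde T_+M_+^3)\geq c_0^3/8-o(1)$. This contradicts \eqref{E:test}.
\end{proof}

We now relate $L$ and $K_T$ to the map $\Phi=\Phi_2$. From here on $E=M_n(\bC)$, with the Hilbert--Schmidt inner product, and $\cH\subset E$ is the real subspace of self-adjoint matrices. For $x=(a,b,c,d)\in U(n)^4$, put $w_1=\kappa(a,b)$, $w_2=\kappa(c,d)$, and
\begin{align*}
(p_1,\dots,p_4)&=(1,\ a,\ w_1,\ w_1c),\\
(u_1,\dots,u_4)&=(aba^*,\ w_1a^*,\ w_1cdc^*w_1^*,\ w_1w_2c^*w_1^*).
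\end{align*}
Take $U_j(A)=u_jAu_j^*$ in the definition of $J_k$, $L$ and $K_T$. For $\xi\in\cH^4$, define $x^\xi\in U(n)^4$ by
\begin{equation}\label{E:move}
x^\xi_j=\exp(ip_j^*\xi_jp_j)\,x_j .
\end{equation}
Moving the exponentials to the left, we find that $\Phi(x^\xi)=e^{iJ_1\xi}\cdots e^{iJ_8\xi}\,\Phi(x)$. Hence
\begin{equation}\label{E:taylor}
\Phi(x^\xi)=\Big(1+iL\xi+iq(\xi)-\tfrac12(L\xi)^2+O(\|\xi\|_2^3)\Big)\Phi(x),
\end{equation}
uniformly in $x$, where
$$
q(\xi)=\frac i2\sum_{k<l}[J_k\xi,J_l\xi].
$$
Both $L\xi$ and $q(\xi)$ are self-adjoint and traceless.

For $Y\in\cH$, the operator $T(A)=[Y,A]$ on $E$ is self-adjoint and has trace zero. The operator $K_T$ preserves $\cH^4$, and cyclicity of the trace gives $\tr(Yq(\xi))=\frac12\langle K_T\xi,\xi\rangle$. Let $\alpha$ be a centred random vector in $\cH^4$ with covariance operator $Q$. Then $\bar q(Q):=\bE\,q(\alpha)$ depends only on $Q$, is linear in $Q$, and satisfies
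\begin{equation}\label{E:dual}
\tr(Y\bar q(Q))=\tfrac12\tr(QK_T).
\end{equation}

The next proposition writes any traceless matrix as a first order term plus the mean second order effect of a noise. The noise almost lies in $\ker L$.

\begin{prop}\label{P:step}
There is an absolute constant $C_1\geq1$ with the following property. Let $x\in U(n)^4$ and $0<s\leq1$. Let $Z\in\cH$ be traceless, with $\|Z\|\leq1$. Then there are $\beta\in\cH^4$ and a positive semidefinite operator $Q$ on $\cH^4$ such that
$$
L\beta+\bar q(Q)=Z,\qquad \max_j\|\beta_j\|\leq\frac{C_1}s,\qquad Q\leq\frac{C_1}n,\qquad LQL^*\leq\frac{C_1s^2}n .
$$
\end{prop}

\begin{proof}
Let $\mathcal C$ be the set of all $L\beta+\bar q(Q)$ with $\|\beta_j\|\leq1/s$, $0\leq Q\leq1/n$ and $LQL^*\leq s^2/n$. It is a compact convex set of traceless matrices. Put $c_2=\min\{1,\eta/4,c_1/2\}$. We shall show that $c_2Z\in\mathcal C$, which proves the proposition with $C_1=1/c_2$.

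By the separation theorem, it is enough to find, for each $Y\in\cH$, some $A\in\mathcal C$ with $\tr(YA)\geq c_2\tr(YZ)$. Adding a scalar to $Y$ changes neither side. So we may assume that $Y\neq0$ and that $\|Y\|_1\leq\|Y-t\|_1$ for all $t\in\bR$. It suffices to obtain $\tr(YA)\geq c_2\|Y\|_1$. Put
$$
\Delta=\sum_{j=1}^4\|Y-u_j^*Yu_j\|_1.
$$

{\bf Case 1: $\Delta\geq\eta s\|Y\|_1/4$.} We have $\tr(YL\beta)=\sum_j\tr((Y-u_j^*Yu_j)\beta_j)$. The maximum over the allowed $\beta$ is $\Delta/s\geq c_2\|Y\|_1$. Take $Q=0$.

{\bf Case 2: $\Delta<\eta s\|Y\|_1/4$.} Let $T(A)=[Y,A]$, and let $y_1,\dots,y_n$ be the eigenvalues of $Y$. Then
$$
\|T\|_1=\sum_{i,j}|y_i-y_j|=\sum_j\|Y-y_j\|_1\geq n\|Y\|_1 .
$$
The operator $T-U_j^*TU_j$ is the commutator with $Y-u_j^*Yu_j$. Left and right multiplication by a matrix $A$ have trace norm $n\|A\|_1$ on $E$. Thus
$$
\sum_j\|[T,U_j]\|_1\leq2n\Delta\leq\tfrac12\eta s\|T\|_1 .
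$$
Put
$$
D=\frac1s\begin{bmatrix}0&L^*\\L&0\end{bmatrix},\qquad X=\frac1sL\,(1+s^{-2}L^*L)^{-1/2}.
$$
Then $\|[T^{\oplus5},D]\|_1\leq\eta\|T\|_1$. The contraction $X$ is a block of $D(1+D^2)^{-1/2}$. By Proposition \ref{P:lip}(2), the hypotheses of Lemma \ref{L:weight} hold. Here
$$
R=1-X^*X=(1+s^{-2}L^*L)^{-1},\qquad\|LR\|\leq s .
$$
Let $\Theta=1_{(0,\infty)}(RK_TR)$ and $Q_0=R\Theta R/n$. Then $0\leq Q_0\leq1/n$, $LQ_0L^*\leq s^2/n$, and
$$
\tr(Q_0K_T)\geq c_1\|T\|_1/n\geq c_1\|Y\|_1 .
$$
In orthonormal bases taken from $\cH$ and $\cH^4$, the matrices of $L$ and $K_T$ are real. So the entrywise real part $Q=(Q_0+\overline{Q_0})/2$ is an operator on $\cH^4$ which satisfies the same inequalities. Take $\beta=0$ and apply \eqref{E:dual}.
\end{proof}

The factor $1/n$ in the covariance is what makes the next estimate free of the dimension. In the next two lemmas, the constants in $O(\cdot)$ may depend on everything except $N$, $k$ and the sample point.

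\begin{lem}\label{L:walk}
Fix $n$, $\delta,\sigma>0$ and $\rho\geq0$. For each $N$, put $h=\delta/N$. Let $G_0=1,G_1,\dots,G_N$ be random elements of $U(n)$ on a finite probability space, adapted to a filtration $(\cF_k)$. Suppose that
$$
G_{k+1}=\Big(1+i\sqrt h\,\gamma_k+ihb_k-\tfrac h2\gamma_k^2+O(h^{3/2})\Big)G_k,
$$
where $\gamma_k,b_k\in\cH$ are $\cF_{k+1}$-measurable and $O(1)$. Suppose also that
$$
\|\bE(b_k\mid\cF_k)\|\leq\rho,\qquad
\bE\big(e^{\tr(\gamma_kA)}\mid\cF_k\big)\leq e^{\sigma^2\|A\|_2^2/(2n)}\quad(A\in\cH).
$$
Then, for large $N$, with probability at least $9/10$,
$$
\max_k\|G_k-1\|\leq13\sigma\sqrt\delta+\rho\delta+\sigma^2\delta/2 .
$$
\end{lem}

\begin{proof}
The last hypothesis gives $\bE(|\tr(\gamma_kA)|^2\mid\cF_k)\leq\sigma^2\|A\|_2^2/n$, first for $A\in\cH$ and then for all matrices $A$. Take $A=vw^*$, where $v$ is a unit vector, and sum over an orthonormal basis of vectors $w$. This yields $\bE(\gamma_k^2\mid\cF_k)\leq\sigma^2$.

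Put $r_k=ib_k-\gamma_k^2/2$, $\bar r_k=\bE(r_k\mid\cF_k)$ and $S_k=\sqrt h\sum_{j<k}\gamma_jG_j$. Then
$$
G_k-1=iS_k+h\sum_{j<k}\bar r_jG_j+h\sum_{j<k}(r_j-\bar r_j)G_j+O(\sqrt h).
$$
The second term has norm at most $\rho\delta+\sigma^2\delta/2$. The third is a martingale whose Hilbert--Schmidt norm has second moment $O(Nh^2)=O(h)$. By Doob's inequality, its maximal norm tends to zero in probability.

Fix unit vectors $v,w\in\bC^n$. For each $\lambda>0$, the process
$$
\exp\Big(\lambda\operatorname{Re}\langle S_kv,w\rangle-\frac{\lambda^2\sigma^2kh}{2n}\Big)
$$
is a positive supermartingale. Its maximal inequality, with $\lambda=6n/(\sigma\sqrt\delta)$, gives
$$
\mathbb P\Big(\max_k\operatorname{Re}\langle S_kv,w\rangle\geq6\sigma\sqrt\delta\Big)\leq e^{-18n}.
$$
The unit sphere of $\bC^n$ has a $\frac14$-net with at most $9^{2n}$ points, and $\|S_k\|$ is at most twice the maximum of $\operatorname{Re}\langle S_kv,w\rangle$ over pairs from this net. So $\max_k\|S_k\|\leq12\sigma\sqrt\delta$ outside an event of probability at most $9^{4n}e^{-18n}\leq e^{-9}$. The lemma follows.
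\end{proof}

\begin{lem}\label{L:half}
There is an absolute constant $C_2$ with the following property. Let $x\in U(n)^4$, and let $Z\in\cH$ be traceless with $\|Z\|\leq\delta$, where $0<\delta\leq1$. Then there are $x'\in U(n)^4$ and a traceless $Z'\in\cH$ such that
$$
e^{iZ'}\Phi(x')=e^{iZ}\Phi(x),\qquad\|Z'\|\leq\delta/2,\qquad d(x,x')\leq C_2\sqrt\delta .
$$
\end{lem}

\begin{proof}
Put $s=\sqrt\delta/(100\sqrt{C_1})$, $Z_0=Z/\delta$ and $h=\delta/N$. We define a random sequence $x(0)=x,x(1),\dots,x(N)$. Given $x(k)$, let $L_k$ and $q_k$ be the maps associated with it. Choose $\beta_k$ and $Q_k$ by Proposition \ref{P:step}, applied to $x(k)$, $s$ and $Z_0$. Let $\epsilon_k\in\cH^4$ have new independent uniform signs as its coordinates in a fixed orthonormal basis. Put
$$
\alpha_k=Q_k^{1/2}\epsilon_k,\qquad x(k+1)=x(k)^{\sqrt h\,\alpha_k+h\beta_k}.
$$
Let $\cF_k$ be generated by $\epsilon_0,\dots,\epsilon_{k-1}$. The probability space is finite, and $\alpha_k,\beta_k=O(1)$. Since $\cosh t\leq e^{t^2/2}$,
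$$
\bE\big(e^{\langle\alpha_k,\xi\rangle}\mid\cF_k\big)\leq e^{\langle Q_k\xi,\xi\rangle/2}\qquad(\xi\in\cH^4).
$$

By \eqref{E:move}, Lemma \ref{L:walk} applies to each of the four sequences $x_j(k)x_j^*$, with $\sigma^2=C_1$ and $\rho=C_1/s$. It also applies to
$$
G_k=e^{-ikhZ_0}\Phi(x(k))\Phi(x)^* .
$$
Indeed, \eqref{E:taylor} gives the required recursion with
$$
\gamma_k=e^{-ikhZ_0}(L_k\alpha_k)e^{ikhZ_0},\qquad
b_k=e^{-ikhZ_0}\big(L_k\beta_k+q_k(\alpha_k)-Z_0\big)e^{ikhZ_0}.
$$
By Proposition \ref{P:step}, we may take $\sigma^2=C_1s^2$ and $\rho=0$ here.

For large $N$, fix a sample point at which all five estimates hold, and put $x'=x(N)$. Then
\begin{gather*}
d(x,x')\leq13\sqrt{C_1\delta}+100\,C_1^{3/2}\sqrt\delta+C_1\delta/2\leq C_2\sqrt\delta,\\
\max_k\|G_k-1\|\leq\frac{13\delta}{100}+\frac{\delta^2}{20000}\leq\frac\delta4 .
\end{gather*}
Each $G_k$ has determinant one, so $\Lambda(G_k)\in2\pi\mathbb Z$. The function $\Lambda$ is uniformly continuous on the unitaries within $\frac14$ of $1$, and $\|G_{k+1}-G_k\|=O(\sqrt h)$. For large $N$ it follows that $\Lambda(G_N)=\Lambda(G_0)=0$.

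Hence $Z'=-e^{iZ}(\Arg G_N)e^{-iZ}$ is traceless, and $\|Z'\|\leq\pi\delta/8\leq\delta/2$. Since $\Phi(x')=e^{iZ}G_N\Phi(x)$, we have $e^{iZ'}\Phi(x')=e^{iZ}\Phi(x)$.
\end{proof}

\begin{thm}\label{T:open}
There is an absolute constant $C$ with the following property. For every $n$, every $x\in U(n)^4$ and every traceless self-adjoint $Z\in M_n(\bC)$, there is $x'\in U(n)^4$ such that
$$
\Phi_2(x')=e^{iZ}\Phi_2(x),\qquad d(x,x')\leq C\|Z\|^{1/2}.
$$
\end{thm}

\begin{proof}
Suppose that $0<\|Z\|\leq1$. Apply Lemma \ref{L:half} repeatedly, with $\delta=2^{-m}\|Z\|$ for $m=0,1,2,\dots$. The distances between successive tuples have sum at most $4C_2\|Z\|^{1/2}$. So the tuples converge, and their limit is the required $x'$.

If $\|Z\|>1$, choose an integer $k\geq\|Z\|$ and apply the first case $k$ times with $Z/k$. The estimate holds because $d(x,x')\leq2$ for all unitary tuples.
\end{proof}

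\begin{thm}\label{T:genus}
There is an absolute constant $C$ with the following property. Let $g\geq2$, and let $x\in U(n)^{2g}$ satisfy $\delta(x)<2$. Then there is $x'\in U(n)^{2g}$ such that
$$
\Phi_g(x')=e^{2\pi i\omega(x)/n}\,1,\qquad d(x,x')\leq C\sqrt{\delta(x)/g}.
$$
In particular, $x'$ is a representation if $\omega(x)=0$.
\end{thm}

\begin{proof}
The matrix $Z=2\pi\omega(x)/n-\Arg\Phi_g(x)$ is traceless, and $\|Z\|\leq\pi\delta(x)$. Let $m=\lfloor g/2\rfloor\geq g/3$. Write $\Phi_g(x)=W_1\cdots W_mW$, where each $W_j$ is a product of two consecutive commutators, and $W$ is the last commutator or $1$. Put $P_j=W_1\cdots W_{j-1}$.

By Theorem \ref{T:open}, moving the four matrices in $W_j$ by at most $C(\|Z\|/m)^{1/2}$ changes $W_j$ into $W_j'=P_j^*e^{iZ/m}P_jW_j$. By induction, $W_1'\cdots W_j'=e^{ijZ/m}W_1\cdots W_j$. So the new tuple satisfies $\Phi_g(x')=e^{iZ}\Phi_g(x)=e^{2\pi i\omega(x)/n}1$.
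\end{proof}

\section{Almost commuting unitaries}

With only one handle, the count in Lemma \ref{L:count} leaves no spare positive direction. Instead we cut the torus into two cylinders and use Theorem \ref{T:KS}. Reductions to the cylinder also occur in \cite{DHK,HL}. The point here is to make the cut with no loss in the exponent. In this section all constants in $O(\cdot)$ are absolute.

\begin{lem}\label{L:cyl}
Let $H$ be self-adjoint with $\|H\|\leq4$, let $V$ be unitary, and suppose that $\|[H,V]\|\leq\delta$. Then there are a self-adjoint $H'$ and a unitary $V'$ which commute and satisfy $\|H-H'\|+\|V-V'\|=O(\sqrt\delta)$.
\end{lem}

\begin{proof}
We may assume that $\delta$ is small. The matrix $A=V(H+6)$ has singular values in $[2,10]$, and $[A,A^*]=O(\delta)$. Theorem \ref{T:KS} gives a normal matrix $A'=A+O(\sqrt\delta)$. Its singular values lie in $[1,11]$. Put $H'=|A'|-6$ and $V'=A'|A'|^{-1}$. The estimate follows from Proposition \ref{P:lip}(1), applied to $A^*A$ and $A'^*A'$.
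\end{proof}

Fix a smooth, odd, nondecreasing function $f$ on $[-\pi,\pi]$ such that $f(\theta)=\theta$ on $[-1,1]$ and $f=2$ on $[2,\pi]$.

\begin{lem}\label{L:cut}
Let $u,v\in U(n)$. Suppose that $\delta=\|[u,v]\|$ is smaller than a suitable absolute constant, and that $\omega(u,v)=0$. Put $H=f(\Arg u)$ and $e=1_{[-2,2]}(\Arg u)$. Then there is $V\in U(n)$ such that $Ve=ve$ and $[H,V]=O(\delta)$.
\end{lem}

\begin{proof}
The matrix $S=\Arg(vuv^*u^*)$ is traceless. So the path $u_t=e^{itS}u$, $0\leq t\leq1$, has constant determinant. It joins $u$ to $vuv^*$, and $\|u_t-u\|\leq\delta$.

Choose a real function $f_0\in C^\infty(\bT)$ with $f_0(e^{i\theta})=f(\theta)$ for $|\theta|\leq3$. The operator $H-f_0(u)$ is supported on the spectral subspace where $|\Arg u|\geq3$. Hence Proposition \ref{P:lip}(1) gives
\begin{equation}\label{E:loc}
(H-f_0(u_t))\,1_{[-5/2,5/2]}(\Arg u_t)=O(\delta).
\end{equation}
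For $2\leq r\leq\frac52$, put $e_{t,r}=1_{[-r,r]}(\Arg u_t)$. By \eqref{E:loc}, $[H,e_{t,r}]=O(\delta)$. The function $f^2-4$ is smooth on the circle and vanishes for $|\theta|\geq2$, so $(H^2-4)(1-e_{t,r})=O(\delta)$. Thus the compression $H_{t,r}$ of $H$ to the range of $1-e_{t,r}$ has its spectrum within $O(\delta)$ of $\{-2,2\}$.

Let $m(t,r)$ be the number of negative eigenvalues of $H_{t,r}$. Let $\theta_1(t,r),\dots,\theta_n(t,r)$ be the arguments of the eigenvalues of $u_t$, taken in $[-r,2\pi-r)$. Define
$$
\ell(t,r)=\sum_{j=1}^n\theta_j(t,r)-2\pi m(t,r).
$$

We claim that $\ell(t,r)$ does not depend on $r$. Let $r<r'$, and let $p_+$ and $p_-$ be the spectral projections of $\Arg u_t$ for $(r,r']$ and $[-r',-r)$. By \eqref{E:loc},
$$
H_{t,r}=H_{t,r'}\oplus2p_+\oplus(-2p_-)+O(\delta).
$$
So $m(t,r)-m(t,r')=\tr p_-$. The two sums of arguments differ by $2\pi\tr p_-$, and the claim follows.

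Given $t_0$, choose $r$ so that $e^{\pm ir}$ are not eigenvalues of $u_{t_0}$. Near $t_0$ the sum of the arguments and the projection $e_{t,r}$ are continuous, and $m(t,r)$ is constant. Therefore $\ell$ is continuous in $t$. Since $e^{i\ell}=\det u_t$ is constant, $\ell$ is constant. The matrices $u_0$ and $u_1$ have the same eigenvalues, so
$$
m(0,2)=m(1,2).
$$

Now $e_{0,2}=e$ and $e_{1,2}=vev^*$. Hence the negative spectral subspaces of $H_{0,2}$ and $H_{1,2}$ have equal dimensions, and so do the positive ones. Let $V=v$ on the range of $e$. On the range of $1-e$, let $V$ map the two spectral subspaces of $H_{0,2}$ isometrically onto the corresponding subspaces of $H_{1,2}$. Then $V$ is unitary and $(HV-VH)(1-e)=O(\delta)$. Finally, \eqref{E:loc} gives
$$
HVe=He_{1,2}v=f_0(u_1)e_{1,2}v+O(\delta)=VHe+O(\delta).
$$
\end{proof}

\begin{thm}\label{T:torus}
There is an absolute constant $C$ with the following property. If $u,v\in U(n)$, $\|[u,v]\|<2$ and $\omega(u,v)=0$, then there are commuting $u',v'\in U(n)$ such that
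$$
\|u-u'\|+\|v-v'\|\leq C\|[u,v]\|^{1/2}.
$$
\end{thm}

\begin{proof}
We may assume that $\delta=\|[u,v]\|$ is small. Take $H$ and $V$ from Lemma \ref{L:cut}, and then $H'$ and $V'$ from Lemma \ref{L:cyl}. The projection $P=1_{[-1/2,1/2]}(H')$ commutes with $H'$ and $V'$. Proposition \ref{P:lip}(1), applied to $H$ and $H'$, gives
\begin{equation}\label{E:P}
1_{[1,\pi]}(|\Arg u|)\,P=O(\sqrt\delta),\qquad1_{[0,1/4]}(|\Arg u|)\,(1-P)=O(\sqrt\delta).
\end{equation}
On the spectral subspace where $|\Arg u|<1$, we have $u=e^{iH}$ and $v=V$. Therefore
\begin{equation}\label{E:first}
uP=e^{iH'}P+O(\sqrt\delta),\qquad vP=V'P+O(\sqrt\delta).
\end{equation}
For a unitary matrix $w$ we have $\|Pw(1-P)\|=\|(1-P)wP\|$, because $PwP$ and its adjoint have the same singular values. So \eqref{E:first} shows that $[P,u]$ and $[P,v]$ are $O(\sqrt\delta)$.

Let $u_0$ and $v_0$ be the compressions of $u$ and $v$ to the range of $1-P$. A product of two off-diagonal blocks is $O(\delta)$. Thus, on this range,
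$$
u_0^*u_0=1+O(\delta),\qquad v_0^*v_0=1+O(\delta),\qquad[u_0,v_0]=O(\delta).
$$
The unitary polar factors satisfy $\hat u=u_0+O(\delta)$ and $\hat v=v_0+O(\delta)$, so $[\hat u,\hat v]=O(\delta)$.

By the second estimate in \eqref{E:P}, every unit vector $\xi$ in the range of $1-P$ satisfies
$$
\|(\hat u-1)\xi\|\geq2\sin\tfrac18-O(\sqrt\delta)\geq\tfrac15 .
$$
Hence $\hat H=\Arg(-\hat u)$ is a fixed smooth function of $\hat u$, and $[\hat H,\hat v]=O(\delta)$. Lemma \ref{L:cyl} gives a commuting pair $H'',V''$ within $O(\sqrt\delta)$ of $\hat H,\hat v$. Take
$$
u'=e^{iH'}P\oplus(-e^{iH''}),\qquad v'=V'P\oplus V''.
$$
\end{proof}

Theorems \ref{T:genus} and \ref{T:torus} together prove \eqref{E:main}.

\section{Optimality and non-orientable surfaces}

Part (1) of the next proposition is the obstruction of \cite{K,EL}. It shows that the hypothesis $\omega(x)=0$ is needed. Part (2) shows that the order in \eqref{E:main} cannot be improved.

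\begin{prop}
Let $g\geq1$.
\begin{enumerate}
\item If $\delta(x)<2$ and $\omega(x)\neq0$, then $d(x,x')\geq(2-\delta(x))/(4g)$ for every representation $x'$.
\item For each $0<\delta\leq\frac14$ there is $x\in U(2)^{2g}$, with $\delta(x)=\delta$ and $\omega(x)=0$, such that $d(x,x')\geq\frac16\sqrt{\delta/g}$ for every representation $x'$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Join $x$ to $x'$ by the paths $x_j\exp(it\Arg(x_j^*x_j'))$. Along them $\|\Phi_g-1\|\leq\delta(x)+4g\,d(x,x')$. If this bound is less than $2$, then Proposition \ref{P:branch} gives $\omega(x)=\omega(x')=0$.

(2) Choose $0<\eps\leq\frac12$ with $2\sin^2\eps=\delta$. Let $\sigma_1,\sigma_2$ be anticommuting self-adjoint unitaries in $M_2(\bC)$. Put $a_1=e^{i\eps\sigma_1}$ and $b_1=e^{i\eps\sigma_2}$, and let the other entries of $x$ be $1$. Then $\delta(x)=\|[a_1,b_1]\|=\delta$. Also $\omega(x)=0$, since the two eigenvalues of $\Phi_g(x)$ are complex conjugates.

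Let $x'$ be a representation, and put $t=d(x,x')$. Using $[a,b]=[a-1,b-1]$, we obtain
$$
\delta-4\eps t-2t^2\leq\|\kappa(a_1',b_1')-1\|\leq\sum_{j=2}^g\|\kappa(a_j',b_j')-1\|\leq2(g-1)t^2 .
$$
So $2\eps t+gt^2\geq\sin^2\eps\geq0.9\,\eps^2$. This forces $t\geq\eps/(4\sqrt g)\geq\frac16\sqrt{\delta/g}$.
\end{proof}

Following \cite{ESS}, a finitely presented group is called \emph{matricially stable} if unitary matrices which almost satisfy its relations are close to unitary matrices which satisfy them exactly. Here both errors are measured in the operator norm, uniformly in the dimension.

\begin{thm}
Let
$$
G=\langle a,b,c,d,y_1,\dots,y_m\mid\kappa(a,b)\kappa(c,d)\,r(y_1,\dots,y_m)\rangle,
$$
where the word $r$ has nonzero exponent sum in some letter. If a tuple in $U(n)$ satisfies the relation up to $\delta$ in norm, then it is within $C\sqrt\delta$ of a tuple in $U(n)$ which satisfies the relation exactly. Here $C$ is an absolute constant.

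In particular, the fundamental group of the connected sum of $k\geq5$ real projective planes is matricially stable.
\end{thm}

\begin{proof}
We may assume that $\delta\leq2$ and that $y_1$ has exponent sum $p\neq0$. Write the value of the relator as $e^{iA}$, where $A=A^*$ and $\|A\|\leq\pi\delta/2$. Put $\tau=\tr A/n$. Replace $y_1$ by $e^{-i\tau/p}y_1$. This moves $y_1$ by at most $\pi\delta/2$, and the relator becomes $e^{i(A-\tau)}$. Now apply Theorem \ref{T:open} to $(a,b,c,d)$, with $Z=\tau-A$.

For the last assertion, take $r=y_1^2\cdots y_{k-4}^2$.
\end{proof}

This argument needs two handles, so it does not cover the hyperbolic non-orientable surfaces with $k=3$ and $k=4$.

\end{document}
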